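\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[hcentering,hscale=0.71,vscale=0.73]{geometry}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sym}[1]{\mathrm{S}_{#1}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Units}{\mathbf{U}}

\begin{document}

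\title{Density of Unit Lattices of Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R27; Secondary 11H06, 12E25, 22E40}
\keywords{Unit lattice, shape, fundamental units, Hilbert irreducibility,
  periodic torus}

\begin{abstract}
Let $K$ be a number field with $r_1$ real and $r_2$ complex places.
The logarithms of its units form a lattice of rank $r_1+r_2-1$,
the \emph{unit lattice} of $K$.
The question of which shapes such lattices can have goes back to
Margulis and Gromov.
David and Shapira conjectured that the shapes coming from totally real
cubic orders are dense, and Dang, Gargava and Li confirmed this by
using non-maximal orders.
We prove density for full rings of integers, in every signature with
unit rank at least two.
Fields with symmetric Galois group are enough.
The proof determines the complete unit group for almost all members of
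a family of fields attached to an integer vector $k$.
Modulo signs, this group is the lattice of integer vectors orthogonal
to $k$.
As an application, the period lattices of compact diagonal orbits in
$\SL(n,\R)/\SL(n,\Z)$ are dense up to scaling for every $n\geq 3$,
and the same holds in certain compact quotients of $\SL(n,\R)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $n$ with $r_1$ real and $r_2$
complex places, and put $r=r_1+r_2$.
By Dirichlet's theorem, the logarithmic embedding maps the units of
the ring of integers of $K$ onto a lattice of rank $r-1$.
We call it the \emph{unit lattice} of $K$.
Its covolume is essentially the regulator, and its class up to scaling
and isometry is its \emph{shape}.
Regulator and shape together govern how evenly one can spread the
absolute values of a number by multiplying it with a unit.
For totally real fields and their orders, the shapes also describe the
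compact orbits of the diagonal group in $\SL(n,\R)/\SL(n,\Z)$,
the so-called periodic tori.

The question of which shapes occur is attributed to Margulis and
Gromov (see \cite{DS,CRH}).
It has content as soon as $r\geq 3$.
David and Shapira~\cite{DS} conjectured that the shapes of totally
real cubic orders are dense in the modular surface, and they found
countably many curves in the closure.
Corso and Rodriguez Hertz~\cite{CRH} showed that this set of shapes is
unbounded, and Dang, Gargava and Li~\cite{DGL} proved that it is dense.
The latter proof passes to suborders in order to obtain many
sublattices of a known unit lattice, so it does not apply to rings of
integers.
For special Galois groups the shapes are confined to thin sets.
Cyclic cubic fields, for instance, only give the hexagonal lattice, and
dihedral examples are studied in~\cite{HHV}.
As far as we know, density has not been established for rings of
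integers in any signature, nor for orders of degree larger than three.

In this paper we settle the density question in every signature.
In Theorem~\ref{t:dense} we show that, whenever $r\geq 3$, every
lattice of rank $r-1$ is a limit of rescaled unit lattices of fields of
signature $(r_1,r_2)$.
No rotation is needed, and the fields can be chosen with Galois group
$\Sym{n}$.
In Theorem~\ref{t:tori} we deduce the corresponding statement for
periodic tori in all dimensions.

The fields are easy to write down.
In the totally real case, fix integers $1<k_1<\dots<k_n$ and let
$\theta$ be a root of
\[
  (X-t^{k_1})(X-t^{k_2})\dotsm(X-t^{k_n})-X ,
\]
where $t$ is a large integer.
The numbers $\theta-t^{k_i}$ are not units, but they generate the
$k_i$th powers of one and the same ideal.
Hence $\prod_i(\theta-t^{k_i})^{e_i}$ is a unit whenever
$\sum_i k_ie_i=0$.
By Theorem~\ref{t:units}, for almost all $t$ these products and their
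negatives are \emph{all} the units of $\Q(\theta)$.
The lattices orthogonal to integer vectors $k$ have dense shapes, and
this property carries over to the unit lattices.

One step in proving that there are no further units resembles an argument of
Ladisch and Sch\"urmann~\cite[Section~5]{LS} from the study of lattice
orbit polytopes.
They let a group of units act on integer points, use a fundamental
domain of its logarithmic lattice to move each point into a balanced
position, and conclude that only finitely many classes remain.
They also observe that any subgroup with a full logarithmic lattice can
be used for this.
We take the explicit units above as the subgroup, and the unknown units
as the points to be moved.
This leaves a number of classes that is bounded independently of $t$.
Hilbert's irreducibility theorem and a computation in $\Z[[T]]$ then
eliminate all classes but one.
We never need to know the ring of integers, or even the discriminant of
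the field.

Our polynomials have classical relatives.
Ankeny, Brauer and Chowla~\cite{ABC} used $\prod_i(X-a_i)+1$ to obtain
fields with small regulator.
Producing units from known powers of small ideals is a standard device
for real quadratic fields, see Yamamoto~\cite{Yam}, and the analogues
of our fields for $n=2$ are of the kind studied by Shanks and
Williams~\cite{Wil}.

Section~\ref{s:prelim} fixes notation and contains the balancing lemma.
Section~\ref{s:family} introduces the polynomials for an arbitrary
signature.
We determine the unit groups in Section~\ref{s:units} and prove density
in Section~\ref{s:dense}.
The last section treats periodic tori.

\section{Preliminaries on unit lattices}
\label{s:prelim}

Throughout, $r_1,r_2\geq 0$ are fixed integers with
$r:=r_1+r_2\geq 3$, and $n:=r_1+2r_2$.
We put $d_j=1$ for $j\leq r_1$ and $d_j=2$ for $r_1<j\leq r$.
On $\R^r$ we use the standard scalar product $x\cdot y$ and the
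\emph{maximum} norm $\norm{x}$.
Let
\[
  H=\{x\in\R^r \mid x_1+\dots+x_r=0\}.
\]
Suppose that $K$ has signature $(r_1,r_2)$, and let
$\sigma_1,\dots,\sigma_r\colon K\to\C$ represent its infinite places,
the real ones coming first.
We write $\Units_K$ for the unit group of the ring of integers of $K$,
and define
\[
  L\colon K^{*}\to\R^r,\qquad
  L(a)=\bigl(d_j\log\abs{\sigma_j(a)}\bigr)_{j=1}^{r}.
\]
The unit lattice $L(\Units_K)$ is a full lattice in $H$.

\begin{defi}
A set of full lattices in $H$ is \emph{dense up to scaling} if the
following holds.
For every basis $v_1,\dots,v_{r-1}$ of $H$ and every $\varepsilon>0$,
some lattice in the set has a basis $w_1,\dots,w_{r-1}$ such that
$\norm{c^{-1}w_i-v_i}<\varepsilon$ for some $c>0$ and all $i$.
\end{defi}

Such a set has dense image in the space of shapes, whichever Euclidean
structure on $H$ is used to define shapes.

By an \emph{$\Sym{n}$-field} we mean a field of signature $(r_1,r_2)$
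whose normal closure has Galois group $\Sym{n}$.
It has no subfields other than $\Q$ and itself, and it is not abelian.
So every unit $u\neq\pm1$ generates the field, and the only roots of
unity are $\pm 1$.

\begin{lemm}\label{l:count}
Let $B\geq 3$. With implied constants depending only on $n$, we have:
\begin{enumerate}
\item[(a)] An $\Sym{n}$-field has $O((\log B)^r)$ units $u$ with
  $\norm{L(u)}\leq\log B$.
\item[(b)] Up to isomorphism, only $O(B^{n^2})$ of the
  $\Sym{n}$-fields have a unit $u\neq\pm1$ with
  $\norm{L(u)}\leq\log B$.
\end{enumerate}
\end{lemm}

\begin{proof}
The minimal polynomial of a unit as in (b) has degree $n$ and integer
coefficients of absolute value at most $2^nB^n$, and it determines the
field. This proves (b).
In particular, only finitely many polynomials belong to units
$u\neq\pm1$ with $\norm{L(u)}\leq \log 3$.
These units have $L(u)\neq0$ by Kronecker's theorem.
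So the nonzero vectors in the unit lattices of $\Sym{n}$-fields have
norm bounded below in terms of $n$, and (a) follows by comparing
volumes.
\end{proof}

The next lemma resembles the balancing argument
in~\cite[Section~5]{LS}.

\begin{lemm}\label{l:balance}
Let $K$ be an $\Sym{n}$-field, and let $u_1,\dots,u_{r-1}$ be units
such that the $L(u_i)$ form a basis of $H$.
Suppose that $\norm{L(u_i)}\leq R$ for all $i$, and that
$\norm{L(u)}\geq\mu>0$ for all units $u\neq\pm1$.
Then $E=\langle -1,u_1,\dots,u_{r-1}\rangle$ has index at most
$(1+2rR/\mu)^r$ in $\Units_K$.
\end{lemm}

\begin{proof}
Given a unit $u$, write $L(u)=\sum_i x_iL(u_i)$ with $x_i\in\R$.
Multiplication by $\prod_i u_i^{-\lfloor x_i\rfloor}$ moves $L(u)$ into
the parallelepiped spanned by the $L(u_i)$.
Thus every coset of $E$ has a representative $u$ with
$\norm{L(u)}\leq rR$.
The quotient of representatives of two different cosets is not $\pm1$.
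Therefore the open cubes of side $\mu$ centered at the points $L(u)$
are disjoint, and they all lie in a cube of side $2rR+\mu$.
\end{proof}

We say that a property holds for \emph{almost all} $t$ if the positive
integers $t$ for which it fails have natural density zero.
We need Hilbert's irreducibility theorem in the following form.

\begin{thm}[{see \cite[Chapter~3]{Ser}}]\label{t:hilbert}
Let $P\in\Q(T)[X]$ be monic and irreducible.
For almost all $t$, the polynomial $P(t,X)$ is defined and irreducible
over $\Q$, and its Galois group is that of $P$ over $\Q(T)$.
\end{thm}

\section{A family of polynomials}
\label{s:family}

Consider the open cone
\[
  \mathcal{C}=\{k\in\R^r \mid 0<k_1/d_1<k_2/d_2<\dots<k_r/d_r\}.
\]

\begin{defi}
A vector $k\in\mathcal{C}\cap\Z^r$ is \emph{admissible} if $k_1>d_1$.
For such a vector we set
\[
  g_i(T,X)=
  \begin{cases}
    X-T^{k_i} & \text{if } i\leq r_1,\\
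    X^2-(1+T)X+T^{k_i} & \text{if } i>r_1,
  \end{cases}
\]
and
\[
  f=g_1g_2\dotsm g_r-X,\qquad
  \Lambda_k=\{e\in\Z^r\mid k\cdot e=0\}.
\]
\end{defi}

Fix an admissible $k$, and put $\rho_i=k_i/d_i$ and
$s=k_1+\dots+k_r$.
Then $1<\rho_1<\dots<\rho_r$ and $k_1<\dots<k_r$.
The polynomial $f$ is monic of degree $n$ in $X$.

\begin{lemm}\label{l:galois}
The polynomial $f$ is irreducible over $\Q(T)$, with Galois group
$\Sym{n}$.
\end{lemm}

\begin{proof}
We have $f(1,X)=(X-1)^n-X$, and so $f(1,X+1)=X^n-X-1$.
This trinomial is irreducible over $\Q$ by Selmer~\cite{Sel}, and its
Galois group is $\Sym{n}$ by Osada~\cite{Osa}.
The Galois group of a separable specialization embeds into the Galois
group over $\Q(T)$.
\end{proof}

Let $F=\Q(T)(\Theta)$, where $\Theta$ is a root of $f$, and put
$Y_i=g_i(T,\Theta)$.
When $t$ is a positive integer and $f(t,X)$ is irreducible, we
similarly let $K_t=\Q(\theta)$ with $f(t,\theta)=0$, and put
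$y_i=g_i(t,\theta)$.
For $e\in\Z^r$ we abbreviate $Y^e=\prod_iY_i^{e_i}$ and
$y^e=\prod_iy_i^{e_i}$.

Write $g_i=Xh_i+c_i$, where $c_i=\pm T^{k_i}$, and where $h_i$ is
either $1$ or $X-1-T$.
Since $\Theta=Y_1\dotsm Y_r$, we obtain
\begin{equation}\label{e:key}
  c_i=Y_i\Bigl(1-h_i(T,\Theta)\prod_{j\neq i}Y_j\Bigr).
\end{equation}
The same identity holds for $t$, $\theta$ and the $y_i$.
In particular, $y_i\neq 0$.

\begin{lemm}\label{l:isunit}
If $e\in\Lambda_k$, then $y^e$ is a unit of the ring $\Z[\theta]$.
\end{lemm}

\begin{proof}
It suffices to check this in the localization at each maximal ideal
$\mathfrak{m}$ of $\Z[\theta]$.
If $\theta\notin\mathfrak{m}$, then no $y_i$ lies in $\mathfrak{m}$,
because $\theta=y_1\dotsm y_r$.
Suppose that $\theta\in\mathfrak{m}$.
Then some $y_j$ lies in $\mathfrak{m}$.
As $y_i\equiv\pm t^{k_i}\pmod{\theta}$ for all $i$, it follows first
that $t\in\mathfrak{m}$, and then that every $y_i$ lies in
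$\mathfrak{m}$.
By \eqref{e:key}, $y_i$ is now the product of $t^{k_i}$ and a local
unit.
Since $k\cdot e=0$, the powers of $t$ cancel in $y^e$.
\end{proof}

The next lemma says that the $Y_i$ have no unexpected roots.

\begin{lemm}\label{l:noroots}
Let $\ell$ be a prime and $e\in\Z^r$.
If $Y^e$ or $-Y^e$ is an $\ell$th power in $F$, then $e\in\ell\Z^r$.
\end{lemm}

\begin{proof}
Each $g_i(0,X)$ is divisible by $X$.
Hence $f(0,0)=0$ and $(\partial f/\partial X)(0,0)=-1$.
By Hensel's lemma, $f$ has a root in $T\Z[[T]]$.
Identifying $\Theta$ with this root, we view $F$ as a subfield of the
field of fractions of $\Z[[T]]$.
Then all $Y_i$ lie in $T\Z[[T]]$, and \eqref{e:key} shows that
\[
  W_i:=Y_i/c_i=\Bigl(1-h_i(T,\Theta)\prod_{j\neq i}Y_j\Bigr)^{-1}
  \in 1+T\Z[[T]].
\]
So $Y_j$ has lowest term $\pm T^{k_j}$.
As $h_i(T,\Theta)$ has constant term $\pm1$, the same formula gives
\begin{equation}\label{e:W}
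  W_i=1\pm T^{\,s-k_i}+(\text{higher terms}).
\end{equation}

Suppose that $\eta^{\ell}=\pm Y^e$ with $\eta\in F$ and
$e\notin\ell\Z^r$.
After multiplying $\eta$ by powers of the $Y_i$, we may assume that
$0\leq e_i<\ell$ for all $i$.
The ring $\Z[[T]]$ is factorial, hence integrally closed, and so
$\eta\in\Z[[T]]$.
Comparing lowest terms, we find $\eta=\pm T^a\omega$ with
$\omega\in1+T\Z[[T]]$ and $\omega^{\ell}=\prod_iW_i^{e_i}$.
Let $j$ be the largest index with $e_j\neq0$.
The exponents $s-k_i$ are strictly decreasing, so \eqref{e:W} yields
\[
  \omega^{\ell}=1\pm e_jT^{\,s-k_j}+(\text{higher terms}).
\]
But if $bT^m$ is the lowest term of $\omega-1$, then $\ell bT^m$ is the
lowest term of $\omega^{\ell}-1$.
Thus $\ell$ divides $e_j$, a contradiction.
\end{proof}

We turn to the infinite places.
For any $k\in\mathcal{C}$, let $M(k)=(m_{ij})$ be the symmetric
$r\times r$ matrix with
\[
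  m_{ij}=d_ik_j\quad(i<j),\qquad
  m_{jj}=k_j-\sum_{i\neq j}m_{ij}.
\]
It depends linearly on $k$, and $m_{ij}=d_id_j\max(\rho_i,\rho_j)$ for
$i\neq j$.

\begin{lemm}\label{l:asymp}
Let $k$ be admissible, and let $t$ run through large integers for which
$f(t,X)$ is irreducible.
Then $K_t$ has signature $(r_1,r_2)$, and its places can be numbered so
that
\[
  L(y^e)=(\log t)\,M(k)e+o(1)\qquad(t\to\infty)
\]
for each fixed $e\in\Z^r$.
For $j\leq r_1$, the sign of $\sigma_j(y_i)$ depends only on $i$ and
$j$, and not on $k$ or $t$.
\end{lemm}

\begin{proof}
Fix $j$ and substitute $X=t^{\rho_j}z$.
Since all $\rho_i$ exceed $1$, we have
\begin{equation}\label{e:limit}
  \frac{g_i(t,t^{\rho_j}z)}{t^{\,d_i\max(\rho_i,\rho_j)}}
  \longrightarrow
  \begin{cases}
    z^{d_i} & \text{if } i<j,\\
    z^{d_j}+(-1)^{d_j} & \text{if } i=j,\\
    (-1)^{d_i} & \text{if } i>j,
  \end{cases}
\end{equation}
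locally uniformly in $z\in\C$.
The number $N_j=\sum_id_i\max(\rho_i,\rho_j)$ is larger than $\rho_j$.
So $t^{-N_j}f(t,t^{\rho_j}z)$ converges to the product of the limits in
\eqref{e:limit}.

If $d_j=1$, this product has a simple zero at $z=1$.
By Hurwitz's theorem, $f(t,X)$ has exactly one root $\theta_j$ with
$\theta_j/t^{\rho_j}$ close to $1$, and this root is real because it is
unique.
If $d_j=2$, we obtain in the same way a root $\theta_j$ with
$\theta_j/t^{\rho_j}\to\sqrt{-1}$, together with its complex conjugate.
As the $\rho_j$ are distinct, this accounts for all $n$ roots.
We put $\sigma_j(\theta)=\theta_j$.

For $i\neq j$, \eqref{e:limit} gives
$d_j\log\abs{\sigma_j(y_i)}=m_{ij}\log t+o(1)$.
The relation $y_j=\theta/\prod_{i\neq j}y_i$ then gives the same
formula for $i=j$.
At a real place, the signs for $i\neq j$ can be read off from
\eqref{e:limit}, and the remaining sign is determined by $\theta_j>0$.
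\end{proof}

\begin{lemm}\label{l:iso}
For every $k\in\mathcal{C}$, the matrix $M(k)$ maps the hyperplane
$k^{\perp}\subset\R^r$ bijectively onto $H$.
\end{lemm}

\begin{proof}
The $j$th column of $M(k)$ has sum $k_j$, so $k^{\perp}$ is mapped into
$H$.
Let $e\in k^{\perp}$, and write $s=\sum_jk_j$ as before.
Lagrange's identity gives
$s\sum_jk_je_j^2=\sum_{i<j}k_ik_j(e_i-e_j)^2$.
Therefore
\begin{align*}
  e\cdot M(k)e
  &=\sum_jk_je_j^2-\sum_{i<j}m_{ij}(e_i-e_j)^2\\
  &=-\sum_{i<j}k_j\Bigl(d_i-\frac{k_i}{s}\Bigr)(e_i-e_j)^2 .
\end{align*}
Since $k_i<s$, this is negative unless all $e_i$ are equal, and in that
case $e=0$.
So $M(k)$ is injective on $k^{\perp}$.
\end{proof}

\section{Fundamental units}
\label{s:units}

In this section $k$ is a fixed admissible vector.
Implied constants may depend on $k$.

\begin{thm}\label{t:units}
For almost all $t$, the field $K_t$ is an $\Sym{n}$-field, and
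\[
  \{\pm1\}\times\Lambda_k\to\Units_{K_t},\qquad
  (\pm1,e)\mapsto\pm y^e,
\]
is an isomorphism.
\end{thm}

The proof takes three lemmas.
The first two show that $K_t$ rarely has a unit which is much smaller
than the known ones, so that Lemma~\ref{l:balance} bounds the index of
the known units.
The third one removes the finitely many possibilities that are left.

Fix a basis $b_1,\dots,b_{r-1}$ of $\Lambda_k$.
Call $t\geq3$ \emph{regular} if $K_t$ is an $\Sym{n}$-field and the
vectors $L(y^{b_i})$ form a basis of $H$.
By Theorem~\ref{t:hilbert} and Lemmas~\ref{l:galois}, \ref{l:asymp}
and~\ref{l:iso}, almost all $t$ are regular.

We also use the ring $\mathcal{A}=\Q[T,T^{-1}][\Theta]$.
It is free of rank $n$ over $\Q[T,T^{-1}]$, and by \eqref{e:key} it
contains every $Y^e$.
For regular $t$ we have $\mathcal{A}/(T-t)=K_t$, and $Y^e$ specializes
to $y^e$.

\begin{lemm}\label{l:samefield}
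For every field $K$ and $B\geq3$, the number of regular $t\leq B$ with
$K_t\cong K$ is $O((\log B)^r)$, uniformly in $K$.
\end{lemm}

\begin{proof}
Let $P(T,Z)$ be the characteristic polynomial of multiplication by
$Y^{b_1}$ on $\mathcal{A}$.
Then $P(t,Z)$ is the characteristic polynomial of $y^{b_1}\in K_t$.
By Lemmas~\ref{l:asymp} and~\ref{l:iso}, $L(y^{b_1})$ is unbounded as
$t$ grows.
So some coefficient of $P$ is a nonconstant Laurent polynomial in $T$,
and any given polynomial equals $P(t,Z)$ for only $O(1)$ values of $t$.

If $t\leq B$ and $K_t\cong K$, then $P(t,Z)$ is the characteristic
polynomial of a unit $u$ of $K$ with $\norm{L(u)}=O(\log B)$.
There are $O((\log B)^r)$ such units, by Lemma~\ref{l:count}(a).
\end{proof}

\begin{lemm}\label{l:nosmall}
Put $\delta=1/(2n^2)$.
For almost all $t$, every unit $u\neq\pm1$ of $K_t$ satisfies
$\norm{L(u)}\geq\delta\log t$.
\end{lemm}

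\begin{proof}
Let $B$ be large, and suppose that the assertion fails for a regular
$t\leq B$.
By Lemma~\ref{l:count}(b), applied to $B^{\delta}$, the field $K_t$
belongs to a list of $O(B^{1/2})$ fields.
By Lemma~\ref{l:samefield}, there are only $O(B^{1/2}(\log B)^r)$ such
values of $t$.
\end{proof}

\begin{lemm}\label{l:special}
Fix a prime $\ell$ and a vector $e\in\Z^r\setminus\ell\Z^r$.
For almost all $t$, neither $y^e$ nor $-y^e$ is an $\ell$th power in
$K_t$.
\end{lemm}

\begin{proof}
Fix a sign $\epsilon=\pm1$.
By Lemma~\ref{l:noroots}, and since $\ell$ is prime, the polynomial
$Z^{\ell}-\epsilon Y^e$ is irreducible over $F$.
The ring $\mathcal{A}'=\mathcal{A}[Z]/(Z^{\ell}-\epsilon Y^e)$ is free
of rank $n\ell$ over $\Q[T,T^{-1}]$, and it becomes a field after
extending scalars to $\Q(T)$.
Choose a primitive element $\xi$ of this field with
$\xi\in\mathcal{A}'$.
Its characteristic polynomial is irreducible over $\Q(T)$, and by
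Theorem~\ref{t:hilbert} it stays irreducible at almost all $t$.
For these $t$, the image of $\xi$ generates a field of degree $n\ell$
inside the $n\ell$-dimensional algebra
\[
  \mathcal{A}'/(T-t)=K_t[Z]/(Z^{\ell}-\epsilon y^e).
\]
So this algebra is a field, and $\epsilon y^e$ is not an $\ell$th power
in $K_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:units}]
For regular $t$, the map in the theorem is well defined by
Lemma~\ref{l:isunit}, and it is injective because the $L(y^{b_i})$ are
independent.
Let $E_t$ be its image.
We apply Lemma~\ref{l:balance} with $u_i=y^{b_i}$.
By Lemma~\ref{l:asymp} we can take $R=O(\log t)$, and by
Lemma~\ref{l:nosmall} we can take $\mu=\delta\log t$ for almost all
$t$.
So there is a constant $J$, independent of $t$, such that
\[
  \abs{\Units_{K_t}:E_t}\leq J\qquad\text{for almost all } t.
\]

Suppose that this bound holds and that $E_t\neq\Units_{K_t}$.
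Then there are a prime $\ell\leq J$ and a unit $u\notin E_t$ with
$u^{\ell}=\pm y^e$ and $e\in\Lambda_k$.
Multiplying $u$ by an element of $E_t$, we can arrange that
$e=\sum_ia_ib_i$ with $0\leq a_i<\ell$.
Here $e\neq0$, since otherwise $u$ would be a root of unity and thus
equal to $\pm1$.
As $\Lambda_k\cap\ell\Z^r=\ell\Lambda_k$, it follows that
$e\notin\ell\Z^r$.
The pair $(\ell,e)$ belongs to a finite set which does not depend on
$t$.
By Lemma~\ref{l:special}, each such pair occurs only for a set of $t$
of density zero.
\end{proof}

\section{Density of shapes}
\label{s:dense}

\begin{thm}\label{t:dense}
Let $r_1+r_2\geq3$.
The unit lattices of the $\Sym{n}$-fields of signature $(r_1,r_2)$ are
dense up to scaling.

More precisely, let $v_1,\dots,v_{r-1}$ be a basis of $H$ and let
$\varepsilon>0$.
Then there are infinitely many such fields whose ring of integers has a
system of fundamental units $u_1,\dots,u_{r-1}$ with
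\[
  \norm{c^{-1}L(u_i)-v_i}<\varepsilon\qquad(1\leq i\leq r-1)
\]
for some $c>0$.
There is a $\gamma>0$ such that, for all large $B$, at least
$B^{\gamma}$ of these fields have discriminant of absolute value at
most $B$.
\end{thm}

In view of Theorem~\ref{t:units}, it remains to study the lattices
$M(k)\Lambda_k$.
The shapes of the $\Lambda_k$ themselves are known to be
equidistributed, see Schmidt~\cite{Sch}.
We must also keep the direction of $k$ under control, and for this we
use an explicit perturbation like that of Sloane, Vaishampayan and
Costa~\cite{SVC}.
The subgroup $\Omega$ below is needed only in the next section.

\begin{lemm}\label{l:approx}
Let $\Omega\leq\Z^r$ be a subgroup of finite index.
As $k$ runs through the admissible vectors, the lattices
$M(k)(\Omega\cap\Lambda_k)$ are dense up to scaling.
\end{lemm}

\begin{proof}
Fix $\kappa\in\mathcal{C}\cap\Z^r$, and let $v_1,\dots,v_{r-1}$ be a
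basis of $H$.
Rational vectors are dense in $\kappa^{\perp}$.
By Lemma~\ref{l:iso}, after an arbitrarily small change of the $v_i$
and a common rescaling, we may thus assume that $v_i=M(\kappa)a_i$ with
linearly independent $a_i\in\Omega\cap\kappa^{\perp}$.

Choose a basis $\omega_1,\dots,\omega_r$ of $\Omega$ such that
$a_i\in\Z\omega_1+\dots+\Z\omega_i$ for all $i<r$.
For a positive integer $N$, put
\[
  b_i=Na_i+\omega_{i+1}\qquad(1\leq i\leq r-1).
\]
The vectors $\omega_1,b_1,\dots,b_{r-1}$ arise from
$\omega_1,\dots,\omega_r$ by a unitriangular integer matrix, so they
also form a basis of $\Omega$.
Hence, if $k\neq0$ is an integer vector orthogonal to all $b_i$, then
$b_1,\dots,b_{r-1}$ is a basis of $\Omega\cap k^{\perp}$.
We choose $k$ in $3\Z^r$.

Now let $N\to\infty$.
Then $b_i/N\to a_i$, and so the hyperplane $k^{\perp}$ tends to
$\kappa^{\perp}$.
With the right choice of sign, $k/\norm{k}\to\kappa/\norm{\kappa}$.
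Since $\mathcal{C}$ is open, $k$ lies in $\mathcal{C}$ for large $N$.
It is then admissible, because $k_1\geq3$.
Finally, $M(k)$ is linear in $k$, and therefore
\[
  \frac{\norm{\kappa}}{N\norm{k}}\,M(k)b_i
  \longrightarrow M(\kappa)a_i=v_i .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dense}]
By Lemma~\ref{l:approx} with $\Omega=\Z^r$, there are an admissible
$k$, a basis $b_1,\dots,b_{r-1}$ of $\Lambda_k$ and a number $c_0>0$
such that $\norm{c_0^{-1}M(k)b_i-v_i}<\varepsilon/2$ for all $i$.
We keep these fixed.
By Theorem~\ref{t:units}, for almost all $t$ the field $K_t$ is an
$\Sym{n}$-field with fundamental units $u_i=y^{b_i}$.
By Lemma~\ref{l:asymp}, the required inequalities hold with
$c=c_0\log t$ once $t$ is large.

The discriminant of $K_t$ divides that of $f(t,X)$, and so its absolute
value is at most $t^C$, for a constant $C$ and all large $t$.
By Lemma~\ref{l:samefield}, the suitable $t\leq B^{1/C}$ yield
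$\gg B^{1/C}/(\log B)^r$ non-isomorphic fields.
Any $\gamma<1/C$ will do.
\end{proof}

\begin{example}
Let $(r_1,r_2)=(3,0)$ and $k=(2,3,4)$, so that $\theta$ is a root of
$(X-t^2)(X-t^3)(X-t^4)-X$.
The lattice $\Lambda_k$ has the basis $(1,-2,1)$, $(2,0,-1)$.
Thus for almost all $t$, the numbers
\[
  u_1=\frac{(\theta-t^2)(\theta-t^4)}{(\theta-t^3)^2},\qquad
  u_2=\frac{(\theta-t^2)^2}{\theta-t^4}
\]
are fundamental units of $\Q(\theta)$.
Here
\[
  M(k)=\begin{pmatrix}-5&3&4\\3&-4&4\\4&4&-4\end{pmatrix},
\]
so $L(u_1)/\log t\to(-7,15,-8)$ and $L(u_2)/\log t\to(-14,2,12)$.
In the modular surface, the shapes converge to the point
$(16+98\sqrt{-3})/169$.
This is close to the square lattice.
\end{example}

\begin{remark}
For fixed $k$, the regulator of $K_t$ has order $(\log t)^{r-1}$ for
almost all $t$, which is expected to be far from typical.
Our method does not decide whether the shapes become equidistributed
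when all $\Sym{n}$-fields of a given signature are ordered by
discriminant.
\end{remark}

\section{Application to periodic tori}
\label{s:tori}

From now on $r_2=0$, so that $n=r\geq3$.
For $x\in H$ write $a(x)=\diag(\exp x_1,\dots,\exp x_n)$, and let
$A=a(H)$.
Let $\Gamma$ be a lattice in $\SL(n,\R)$.
An orbit $Ag\Gamma$ in $\SL(n,\R)/\Gamma$ is compact exactly when
\[
  \{x\in H\mid g^{-1}a(x)g\in\Gamma\}
\]
is a full lattice in $H$.
This is the \emph{period lattice} of the orbit.
The case $\Gamma=\SL(3,\Z)$ of the following theorem is the subject
of~\cite{DGL}.

\begin{thm}\label{t:tori}
Let $n\geq3$, and let $\Gamma$ be one of the following groups.
\begin{enumerate}
\item[(a)] A subgroup of finite index in $\SL(n,\Z)$.
\item[(b)] The group of elements of reduced norm $1$ in a maximal order
  $\mathcal{O}$ of a central division algebra $D$ of degree $n$ over
  $\Q$, where $D$ splits over $\R$ and at every prime modulo which
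  $X^n-X-1$ is reducible.
\end{enumerate}
Then the period lattices of the compact $A$-orbits in
$\SL(n,\R)/\Gamma$ are dense up to scaling.
\end{thm}

The lattices in (b) are cocompact.
They exist for every $n$.
Indeed, by Chebotarev's theorem $X^n-X-1$ is irreducible modulo
infinitely many primes, and one can take $D$ with invariants $1/n$ and
$-1/n$ at two of them and $0$ elsewhere.

\begin{proof}
In case (a), the congruence subgroup theorem~\cite{BLS} provides an
integer $N$ such that $\Gamma$ contains the kernel of reduction modulo
$N$.
In case (b), let $N$ be the product of the primes at which $D$
ramifies.
Given an admissible $k$, we consider large integers
$t\equiv1\pmod N$ for which Theorem~\ref{t:units} holds.
There are infinitely many of them, since the progression has positive
density.
For these $t$,
\begin{equation}\label{e:modN}
  f(t,X)\equiv(X-1)^n-X,\qquad g_i(t,X)\equiv X-1\pmod N .
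\end{equation}

We first embed $K_t$ into the real $n\times n$ matrices by a map
$\iota$.
In case (a), let $\iota(\alpha)$ be the matrix of multiplication by
$\alpha$ in the basis $1,\theta,\dots,\theta^{n-1}$.
In case (b), \eqref{e:modN} shows that $K_t\otimes\Q_p$ is a field for
every prime $p$ dividing $N$.
So $K_t$ splits $D$ and therefore embeds into $D$
\cite[\S\S28, 32]{Rei}.
The image of its ring of integers lies in a maximal order, and all
maximal orders of $D$ are conjugate, by Eichler's theorem
\cite[\S34]{Rei}.
We can thus choose $\iota\colon K_t\to D$ such that
$\iota^{-1}(\mathcal{O})$ is the ring of integers of $K_t$.

In both cases there is a $g\in\SL(n,\R)$ with
\[
  g\,\iota(\alpha)\,g^{-1}
  =\diag(\sigma_1(\alpha),\dots,\sigma_n(\alpha))
  \qquad(\alpha\in K_t).
\]
An element of $\Gamma\cap g^{-1}Ag$ commutes with $\iota(K_t)$, so it
is of the form $\iota(u)$, and $u$ is a totally positive unit.
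Hence the period lattice of $Ag\Gamma$ consists of the vectors $L(u)$,
where $u$ is a totally positive unit with $\iota(u)\in\Gamma$.

By Theorem~\ref{t:units}, the units are the numbers $u=\pm y^e$ with
$e\in\Lambda_k$.
By Lemma~\ref{l:asymp}, the sign vector of $u$ is the value at
$(\pm1,e)$ of a homomorphism $\{\pm1\}\times\Z^n\to\{\pm1\}^n$ which
does not depend on $k$ or $t$.
In case (b), every totally positive unit has $\iota(u)\in\Gamma$.
In case (a), $\iota(u)$ is an integer matrix by Lemma~\ref{l:isunit},
and by \eqref{e:modN} it reduces modulo $N$ to
$\pm S^{e_1+\dots+e_n}$.
Here $S\in\GL(n,\Z/N\Z)$ is the matrix of multiplication by $X-1$ on
$(\Z/N\Z)[X]/((X-1)^n-X)$, which again does not depend on $k$ or $t$.
For totally positive $u$, this reduction decides whether
$\iota(u)\in\Gamma$.

In either case, our conditions on $u$ say that $(\pm1,e)$ lies in a
fixed subgroup of finite index in $\{\pm1\}\times\Z^n$.
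Let $\Omega$ be the projection of this subgroup to $\Z^n$.
The period lattice is then $\{L(y^e)\mid e\in\Omega\cap\Lambda_k\}$.
By Lemma~\ref{l:asymp}, after division by $\log t$ it converges to
$M(k)(\Omega\cap\Lambda_k)$.
Now Lemma~\ref{l:approx} completes the proof.
\end{proof}

The same proof applies if one records the periods of the full diagonal
subgroup of $\SL(n,\R)$ by their absolute values.
One only has to replace total positivity by the condition that the norm
is positive.
The restriction on $D$ in (b) serves to embed the fields $K_t$, and we
expect that the theorem remains true without it.

\end{document}
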